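\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Div}{\mathrm{Div}}\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
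\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}\newcommand{\bG}{\mathbf G}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}
\newcommand{\Phib}{\overline\Phi}\newcommand{\Lot}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\title{Exact length for $\GL_2$ over a $p$-adic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $K$ be any finite extension of $\Q_p$, of degree $d$, with $p>\max\{2,d\}$. We determine the subrepresentations of the $\GL_2(K)$-representations carried by Hecke eigenspaces in the mod $p$ cohomology of Shimura curves. Outside two degenerate families of local Galois representations $\rhobar$, such a representation is a direct sum of copies of one that is irreducible if $\rhobar$ is irreducible, semisimple of length $d+1$ if $\rhobar$ is split, and uniserial of length $d+1$ if $\rhobar$ is nonsplit.
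\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main results}

Let $F$ be a totally real field and $\p$ a place of $F$ above a prime $p$. Put $K=F_\p$, $d=[K:\Q_p]$ and $k=\overline\F_p$. Fix a quaternion algebra $D\neq \mathrm M_2(\Q)$ over $F$ that is split above $p$ and at a single infinite place, a compact open subgroup $\mathsf U^\p$ of $(D\otimes\mathbb A_F^{\infty,\p})^\times$, and a continuous irreducible $\rbar:\Gal_F\to\GL_2(k)$. Writing $\Sh_{\mathsf U}$ for the Shimura curve of level $\mathsf U$, we study the representation
\[
\pi=\varinjlim_{\mathsf U_\p}\Hom_{\Gal_F}\big(\rbar,H^1(\Sh_{\mathsf U^\p\mathsf U_\p,\overline F},k)\big)
\]
of $\GL_2(K)$, which we assume to be nonzero. Let $\rhobar=\rbar^\vee|_{\Gal_K}$ and let $\omega$ be the mod $p$ cyclotomic character.

For $K$ unramified and $\rhobar$ generic and reducible, the work of Breuil and Pa\v sk\=unas \cite{BP} predicts $d+1$ distinct constituents. Breuil, Herzig, Hu, Morra and Schraen \cite{FL} proved that the length is at most $d+1$, and that $\pi$ is uniserial if $\rhobar$ is nonsplit. They assume that $K$ is unramified, that a multiplicity one condition holds, and that $\rbar$ is generic in a sense which forces $p\geq\max\{27,4d+5\}$. Under such assumptions the case $d=2$ and the case of irreducible $\rhobar$ were treated in \cite{HW,CR}. For $d\geq3$ the exact length, and the semisimplicity of $\pi$ for split $\rhobar$, were left open in \cite{FL}. Bertoletti \cite{Ber1,Ber2} then proved finite length without multiplicity one. Most recently Dotto, Le, Le Hung and Morra \cite{DLLM} deduced from \cite{Sor,Zhao} that $\pi$ has finite length for every $K$ and every $p>2$. Their argument does not determine the length.

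\begin{thm}\label{thm:main}
Assume that $p>\max\{2,d\}$ and that $\rhobar^{\rm ss}$ is not a twist of $1\oplus1$ or of $1\oplus\omega$. Then $\pi\cong\pi(\rhobar)^{\oplus r}$ for some $r\geq1$, where $\pi(\rhobar)$ is as follows.
\begin{enumerate}
\item If $\rhobar$ is irreducible, $\pi(\rhobar)$ is irreducible and supersingular.
\item If $\rhobar$ is split, $\pi(\rhobar)=\pi_0\oplus\pi_1\oplus\dots\oplus\pi_d$.
\item If $\rhobar$ is reducible nonsplit, $\pi(\rhobar)$ is uniserial with successive constituents $\pi_0,\pi_1,\dots,\pi_d$.
\end{enumerate}
The $\pi_i$ are irreducible and pairwise non-isomorphic. They are principal series for $i\in\{0,d\}$ and supersingular otherwise. The set $\{\pi_0,\dots,\pi_d\}$ depends only on $\rhobar^{\rm ss}$.
\end{thm}

There is no condition on the ramification of $K$, on the inertial weights of $\rhobar$ or on the level, and no Taylor--Wiles hypothesis. Under the assumptions of \cite{FL} the representation $\pi$ is multiplicity free, so $r=1$ there.

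Theorem \ref{thm:main} comes from a description of all subrepresentations in Galois terms. Put $\bG_n=\Gal_K^n\rtimes S_n$. This group acts on $\rhobar^{\boxtimes n}$, with $S_n$ permuting the factors. Two subspaces are \emph{commensurable} if their intersection has finite codimension in both.

\begin{thm}\label{thm:lattice}
Assume $p>\max\{2,d\}$. There is a nonzero finite-dimensional representation $V(\pi)$ of $\bG_d$ whose lattice of subrepresentations is isomorphic to the lattice of subrepresentations of $\pi$ modulo commensurability. If $\rhobar^{\rm ss}$ is not scalar, then $V(\pi)\cong(\eta^{\boxtimes d})^{\oplus r}$ for a twist $\eta$ of $\rhobar$.
\end{thm}

Thus if $\omega\ne1$ and $\rhobar^{\rm ss}$ is a twist of $1\oplus\omega$, there are still exactly $r(d+1)$ infinite-dimensional constituents. We do not count the one-dimensional ones, which occur in this case already for $K=\Q_p$. We do not identify $V(\pi)$ when $\rhobar^{\rm ss}$ is scalar, and we prove nothing for $p\le\max\{2,d\}$.

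\subsection{Some sketches of proofs}

Let $N\cong K$ be the upper unipotent subgroup and $P=N\rtimes K^\times$ the mirabolic subgroup. The nontrivial characters of $N$ in characteristic $p$ form a perfectoid space $Z$, and $Z/K^\times$ is the space of divisors of degree $d$ on the Fargues--Fontaine curve. The twisted $N$-homology of $\pi$ is a complex $J(\pi)$ on $Z$ from which $\pi|_P$ can essentially be recovered.

In \S\ref{sec:global} we compute $J(\pi)$ on the locus $U$ of reduced divisors. A Shimura curve lives over $K$, and this supplies one more point of the Fargues--Fontaine curve. Using the Igusa stack of \cite{DHKZ}, we show that $J(\rhobar\otimes\pi)$ is symmetric in all $d+1$ points. Together with a relation on the diagonal, this forces $J(\pi)|_U$ to come from $\rhobar^{\boxtimes d}$.

In \S\ref{sec:Phi} we attach to each representation $V$ of $\bG_d$ a representation $\Phi(V)$ of $P$, and we compare their subobjects. This describes $\pi$ up to a \emph{null} subrepresentation, that is, one invisible on $U$. The passage from $U$ to $Z$ rests on the existence of elements of the Iwasawa algebra of $N$ that are small on the discriminant (Proposition \ref{prop:delta}). In \S\ref{sec:end} the same elements rule out null subrepresentations by a growth estimate, which uses the Gelfand--Kirillov dimension computed in \cite{Sor,Zhao}.

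The strategy is modelled on the work of Drinfeld and Laumon \cite{Dri,Lau}, in which the Whittaker coefficients of a Hecke eigensheaf are symmetric powers of a local system. For $\ell$-adic Fourier transforms on the Fargues--Fontaine curve see \cite{AL}. For $K=\Q_p$ the functors $J$ and $\Phi$ are forms of constructions of Colmez \cite{Col}. Fargues's multiplication map \cite{Far} was brought into this subject in \cite{MV}, where it is used to compute a multivariable $(\varphi,\cO_K^\times)$-module of $\pi$ in the generic unramified case.

\subsection{Notation and preliminaries}

Representations are over $k$. We put $G=\GL_2(K)$ and embed $K^\times$ in $P$ by $a\mapsto\mathrm{diag}(a,1)$. A representation of $P$ is only required to be smooth on $N$. It is \emph{$N$-trivial} if $N$ acts trivially. An admissible representation of $G$ with a central character is $N$-trivial if and only if it is finite-dimensional. Its Gelfand--Kirillov dimension is the integer $e$ such that its invariants under $1+p^n\mathrm M_2(\cO_K)$ have dimension $\asymp p^{en}$. We call the $n$ factors of $\Gal_K^n$ the \emph{slots} of $\bG_n$.

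Perfectoid spaces, v-stacks and their products are over $k$, and their cohomology is v-cohomology \cite{ECD}. We write $\cO$ for the structure sheaf in characteristic $p$, $\cO^{++}$ for its topologically nilpotent elements, and
\[\Ob=\cO/\cO^{++}.\]
For $S$ affinoid perfectoid, $R\Gamma(S,\Ob)=\cO(S)/\cO^{++}(S)$. The cohomology of $\Ob$ on qcqs spaces turns cofiltered limits into colimits. The ideal $\cO^{++}(S)$ is flat and idempotent, and modules $M$ built from $\Ob$ satisfy $M=M\otimes\cO^{++}$. For such modules almost isomorphisms are isomorphisms, and geometric points may be taken of rank one, written $\Spa L$.

\section{Representations of the mirabolic subgroup}

We introduce a rank for representations of $P$ and relate it to twisted $N$-homology.

\subsection{The rank}

We show that representations of finite rank are almost injective over compact open subgroups of $N$.

For $Q\in p^\Z$ put $N_Q=Q\cO_K$. A $\Z_p$-basis $(n_i)$ of $N_1$ gives elements $X_i=n_i-1$ of
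\[R=\bigcup_Qk[\![N_Q]\!]=\bigcup_Qk[\![X_1^Q,\dots,X_d^Q]\!].\]
This is a perfect local ring of weak dimension $d$, with maximal ideal $\n=\n^2$. Put $I_Q=(X_1^Q,\dots,X_d^Q)$. Smooth representations of $N$ are the $R$-modules $M=\bigcup M[I_Q]$, and $M[I_Q]=M^{N_Q}$. The $N$-trivial ones are those killed by $\n$, and they are closed under extensions. Let $\ord\delta$ be the least total degree of a monomial of $\delta\in R$. Then $\ord\delta\geq dQ$ implies $\delta\in I_Q$. For $Q'<Q$, the norm element of $N_{Q'}/N_Q$ is $\nu_{Q,Q'}=(X_1\cdots X_d)^{Q-Q'}$.

Let $\lambda$ be Faltings's normalized length \cite{Fal,GR}. It is additive in short exact sequences and is given by
\[\lambda(M)=\sup_E\lim_{Q\to0}Q^d\dim_k(k[N_Q]E),\]
where $E$ runs over the finite-dimensional subspaces of $M$. We have $\lambda(R/I_Q)=Q^d$. Counting the monomials not divisible by an initial monomial of $\delta$ gives
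\begin{equation}\label{eq:count}
\lambda(R/(\delta,I_Q))\leq Q^{d-1}\ord\delta .
\end{equation}
We call $M$ \emph{null} if $\lambda(M)=0$.

\begin{lem}\label{lem:null}
\begin{enumerate}
\item $M$ is null if and only if each of its vectors is killed by elements of arbitrarily small order.
\item If $M$ is injective over every $N_Q$, it has no nonzero null quotient. In particular $M=\n M$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) One direction is \eqref{eq:count}. If all elements killing $v$ have order $\ge dQ$, then $Rv$ surjects onto $R/I_Q$.

(ii) Let $v\in M[I_{Q'}]$ and $Q\geq dQ'+1$. By injectivity $v=\nu_{Q,Q'}v'$ with $v'\in M[I_Q]$. In a null quotient $v'$ is killed by some $\delta$ of order $\leq1$. The annihilator of $\delta$ in $R/I_Q$ lies in $I_{Q'}$, which is the annihilator of $\nu_{Q,Q'}$. Finite group algebras are self-injective, so $\nu_{Q,Q'}\in(\delta,I_Q)$ and $v$ maps to zero.
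\end{proof}

The \emph{rank} of a representation $A$ of $P$ is $\rk A=\lambda(A[I_1])$. The action of $p\in K^\times$ gives $\lambda(A[I_Q])=Q^d\rk A$. For example $C_c^\infty(N,k)$ has rank $1$ and no nonzero null submodule.

\begin{lem}\label{lem:rank}
Let $A$ have finite rank and let $Q'<Q$.
\begin{enumerate}
\item $H^i(N_Q,A)$ is null for $i>0$, and $\nu_{Q,Q'}:A[I_Q]\to A[I_{Q'}]$ has null cokernel. Hence subquotients of $A$ have finite rank, and the rank is additive.
\item Let $f$ be a map from a finitely presented $R/I_Q$-module to $A[I_Q]$. There are $\delta$ of arbitrarily small order such that $\delta f$ factors through a finite free $R/I_Q$-module.
\end{enumerate}
\end{lem}
\begin{proof}
Put $C=N_{Q'}/N_Q$. For a finite-dimensional $k[C]$-module $E$, d\'evissage gives
\[\lambda\big(\Hom_C(E,A[I_Q])\big)\leq\dim E\cdot\lambda(A[I_{Q'}]),\]
with equality if $E$ is free. For a presentation $0\to E'\to k[C]^m\to E\to0$, equality must then hold for $E$ and $E'$, and $\Ext^1_C(E,A[I_Q])$ is null. By dimension shifting all higher $\Ext$ groups are null. The inclusion $k\subset k[C]$ and the colimit over $Q$ give (i). In (ii) the source is $R\otimes_{k[\![N_{Q'}]\!]}E$ for some $Q'$ and $E$. Embed $E$ in $k[C]^m$. The obstruction to extending $f$ lies in a null $\Ext^1$.
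\end{proof}

\begin{lem}\label{lem:GK}
An admissible representation of $G$ of Gelfand--Kirillov dimension $\leq d$ has finite rank.
\end{lem}
\begin{proof}
Let $E$ be a finite-dimensional space of $N_1$-invariants. For large $n$ the space $\mathrm{diag}(p^n,1)E$ is fixed by $1+p^n\mathrm M_2(\cO_K)$, and so are its $N_1$-translates. Hence $\dim k[N_{p^{-n}}]E\leq cp^{dn}$ with $c$ independent of $E$.
\end{proof}

\subsection{The functor $J$}

We localize representations of $N$ on the space of characters of $N$.

Let $Z$ be the analytic locus of $\Spa\widehat R$. It is a qcqs perfectoid space, and $|Z|$ has Krull dimension $d-1$. A map $x:S\to Z$ is a nowhere trivial character $\psi_x:N\to1+\cO^{++}(S)$. At a rank one point $x$ over $Z$ we normalize the valuation by $\val_x(I_1)=1$. Then $\ord=\min_x\val_x$.

Perfect rings are Tor-independent \cite[Lemma 3.16]{BS}. In particular $\Ob(S)\Lot_Rk=0$.

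\begin{lem}\label{lem:kunneth}
Let $\mathcal Y\to Z$ be a qcqs v-stack with a finite $k$-local system $V$, and let $S\to Z$ be affinoid perfectoid. Then
\[R\Gamma(\mathcal Y,V\otimes\Ob)\Lot_R\cO^{++}(S)=R\Gamma(\mathcal Y\times_ZS,V\otimes\Ob).\]
The same holds with $(Z,R)$ replaced by $(\Spa L,\cO_L)$.
\end{lem}
\begin{proof}
The base ring has finite weak dimension, so a hypercover reduces us to $\mathcal Y$ affinoid perfectoid and $V$ trivial. Then $\cO^+(\mathcal Y)\Lot_R\cO^+(S)$ is a perfect ring in degree $0$, whose completion is almost isomorphic to $\cO^+(\mathcal Y\times_ZS)$.
\end{proof}

For a smooth representation $M$ of $N$ put
\[J(M)(S)=M\Lot_R\Ob(S)[-d]=M\Lot_R\cO^{++}(S)[1-d].\]
This is a complex of sheaves on $Z$ in degrees $[0,d]$. It vanishes if $M$ is $N$-trivial, and it is $K^\times$-equivariant if $M$ is a representation of $P$. We write $J_x(M)$ for its value at $x$. It is the $N$-homology of $M\otimes_k\Ob(S)\otimes\psi_x^{-1}$, shifted by $-d$. By Koszul duality, $N$-homology is computed by
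\begin{equation}\label{eq:cores}
(M'\Lot_Rk)[-d]\otimes\omega_N=\varinjlim_{Q\to0}R\Gamma(N_Q,M'),
\end{equation}
where the transition maps are corestrictions. Here $\omega_N=\omega^{\pm1}$ is the character of $K^\times$ on $\varinjlim H^d(N_Q,k)$. In particular $J(M)$ sits in degree $0$ if $M$ is injective over every $N_Q$.

\begin{prop}\label{prop:J}
\begin{enumerate}
\item $R\Gamma(Z,J(M))[d-1]=M\Lot_R\n$.
\item If $M$ is null, then $\mathcal H^0J(M)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Cover $Z$ by the $d$ affinoids on which some $X_j$ generates $I_1\cO^+$. The \v Cech complex of $\cO^{++}$ is the completed sum of those of the twists $\cO(n)$, $n\in\Z[1/p]_{>0}$, on the perfection of $\mathbb P^{d-1}$. So $R\Gamma(Z,\cO^{++})=\widehat\n$.

(ii) At a geometric point $\Spa L$, a class is represented by an $N_Q$-invariant $w\in E\otimes(c^{-1}\cO_L/\m_L)\otimes\psi^{-1}$, with $E\subset M$ finite-dimensional. Let $C=N_{Q'}/N_Q$. Since $M$ is null, the real-valued length of the $\cO_L$-module $\cO_L[C]w$ is $o(|C|)$ as $Q'\to0$. Filter $\cO_L[C]$ by the monomials in the $X_i^{Q'}$, ordered by degree. Multiplication by the complementary monomial maps each graded piece of $\cO_L[C]w$ onto $\cO_L\nu_{Q,Q'}w$. Hence the length of the latter tends to $0$. By \eqref{eq:cores}, $H^0J_x(M)$ is almost zero, hence zero.
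\end{proof}

If a representation $A$ of $P$ is defined over a finite field $\F$, then $J(A)$ carries a bijective Frobenius $\varphi$. It is the tensor product of $\mathrm{diag}(|\F|,1)$ on the $\F$-form of $A$ with the $|\F|$-th power map on $\Ob$. We call a geometric point $x$ of $Z$ \emph{generic} if $\val_x\leq C\ord$ on $R$ for some constant $C$.

\begin{prop}\label{prop:generic}
Let $x:\Spa L\to Z$ be generic and let $A$ have finite rank. Then $J_x(A)$ sits in degree $0$, and it vanishes if and only if $A$ is null. If $A$ is defined over a finite field, the $k$-span $V_x(A)$ of the $\varphi$-invariants is finite-dimensional and $J_x(A)=V_x(A)\otimes_k L/\m_L$.
\end{prop}
\begin{proof}
Let $\varpi$ generate $I_1\cO_L$ and put $\m_Q=\m_L/\varpi^Q\m_L$. All Tor groups, over $R$ or $R/I_Q$, of a null module with $\m_Q$ vanish: by Lemma \ref{lem:null}(i) and genericity they are almost zero. Since $A\Lot_RR/I_Q=R\Gamma(N_Q,A)[d]$, Lemma \ref{lem:rank}(i) identifies the fibre of $\varpi^Q$ on $J_x(A)$ with $A[I_Q]\Lot_{R/I_Q}\m_Q$. This lies in degrees $\leq0$ and also in degrees $\geq0$. So $J_x(A)$ is a divisible module in degree $0$, and
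\[J_x(A)[\varpi^Q]=A[I_Q]\otimes_R\m_Q .\]

Suppose $J_x(A)=0$. Let $v\in A[I_1]$ and take $Q>Cd+1$. By Lemma \ref{lem:rank}(i), $\delta v=\nu_{Q,1}v'$ with $\delta$ of small order. The relation $v'\otimes\varpi=0$ already holds in a finitely presented module. By Lemma \ref{lem:rank}(ii) we get $\delta'v'=\sum a_iv_i$ with $\delta'$ of small order, $v_i\in A[I_Q]$ and $\val_xa_i\geq Q-1$. Then $a_i\in I_1$, so $\delta\delta'v=0$. Thus $A$ is null.

Let $\mathsf T=\varprojlim J_x(A)[\varpi^Q]$, and suppose that the Banach space $\mathsf T[1/\varpi]$ has dimension $\geq n$. As $A[I_1]$ almost generates $\mathsf T/\varpi$, we can choose $v_1,\dots,v_n\in A[I_1]$ successively so that their images are as close to orthonormal as we like. Then $\sum a_iv_i=0$ with $a_i\in R$ forces $\val_xa_i\geq1/2$. Hence $a_i\in I_{Q'}$ for any fixed $Q'\leq1/(2Cd)$, and $nQ'^d\leq\rk A$. So $\mathsf T[1/\varpi]$ is finite-dimensional, and it has a basis of $\varphi$-invariants. The lattice $\mathsf T=\varphi(\mathsf T)$ is almost equal to the one spanned by this basis.
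\end{proof}

\section{Divisors on the Fargues--Fontaine curve}

We describe an explicit cover of $Z$ and construct elements of $R$ that are small on its branch locus.

\subsection{The multiplication map}

We recall results from \cite{Far} and \cite[Ch.~II]{FS}.

Let $\cK$ be the pullback of $\cO(1)$ from the Fargues--Fontaine curve of $\Q_p$ to that of $K$, and fix $\cK\cong\cO(d)$. Write $\BC$ for spaces of global sections. There is a trace map $\tr:\BC(\cK)\to1+\cO^{++}$, and $\psi_x(n)=\tr(nx)$ identifies $\BC(\cK)\smallsetminus0$ with $Z$.

Let $K_\infty$ be a Lubin--Tate extension of $K$. The space $Y_0=\BC(\cO(1))\smallsetminus0$ is the diamond of the completion of $K^{\rm nr}K_\infty$. It equals $\Spa k(\!(T^{1/p^\infty})\!)$ with the Lubin--Tate action of $K^\times$, and $Y_0/K^\times=\Div^1$. For $K'/K$ finite Galois let $Y$ be the diamond of the completion of $K^{\rm nr}K'K_\infty$, and let $\overline Y$ be the limit over $K'$. We write $t_y\in Y_0$ for the image of $y\in Y$.

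The map $Y\to\Div^1$ is a torsor under the corresponding quotient $W$ of the Weil group. By the field of norms, $Y\cong\Spa L_Y$ with $L_Y=k(\!(T^{1/p^\infty})\!)$. A suitable power $\sigma\in W$ of the Frobenius of $K^{\rm nr}K'K_\infty/K'K_\infty$ acts by $T\mapsto T^{p^m}$ with $m>0$. It is central and generates a cocompact subgroup.

Multiplication of sections defines $\mu:Y^d\to Z$. It is equivariant for a homomorphism $W^d\rtimes S_d\to K^\times$, given on each slot by the reciprocity map up to sign. We denote the latter by $a:W\to K^\times$, and use it to identify characters. Let $\Gamma$ be the kernel of $W^d\rtimes S_d\to K^\times$. By \cite{Far}, $\mu$ is a quasi-pro-\'etale cover and each geometric fibre is one $\Gamma$-orbit. The stabilizers embed in $S_d$.

The \emph{diagonals} of $Y^n$ are the closed sets $\{y_j\in Wy_i\}$, $i\neq j$. Let $Y^{(n)}$ be the complement of their union. Put $U=\mu(Y^{(d)})$ and $\Delta=Z\smallsetminus U$. Then $U$ is open and $Y^{(d)}\to U$ is a $\Gamma$-torsor.

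\begin{lem}\label{lem:conn}
A connected space \'etale over $Y^n$ remains connected when the diagonals are removed. If the two pullbacks to $Y^{(2d)}$ of a finite local system on $Y^{(d)}$ are isomorphic, then the local system is constant.
\end{lem}
\begin{proof}
We show that locally constant functions extend across one diagonal. Project to $Y^{n-1}$ by forgetting $y_j$. \'Etale locally on the base, a point of the diagonal has a neighbourhood that is a relative disc around a section $y_j=wy_i$. In each geometric fibre of this disc the diagonal is a compact set of classical points, so its complement is connected. A locally constant function on the complement therefore comes from the base, and extends.

Let $E\to Y^{(d)}$ be the connected Galois cover whose group $M$ is the monodromy group of the local system. The product $E\times E$ is connected by \cite[Thm.~19.5]{ECD}, and it stays connected over $Y^{(2d)}$. So the two pullbacks have joint monodromy $M\times M$, which forces $M=1$.
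\end{proof}

\subsection{A quasi-compact cover}

We compute with Laurent series on $Y^d$.

Let $\Sigma=\{(\sigma^{n_i}):\sum n_i=0\}\subset\Gamma$ and $\cT=Y^d/\Sigma$. The valuations $\ell_i$ of the coordinates $T_i$ define a radius map from $Y^d$ to the open simplex $\mathbb S=\mathbb R_{>0}^d/\mathbb R_{>0}$. Preimages of rational polytopes are affinoid, and $\mathbb S/\Sigma$ is a compact torus. Thus $\cT$ is a qcqs perfectoid space, $\Gamma/\Sigma$ is profinite, and $|\cT|\to|Z|$ is a quotient map. Let $x_0\in Y^{(d)}$ be the Gauss point with $\ell_1=\dots=\ell_d$.

\begin{lem}\label{lem:harnack}
The point $\mu(x_0)$ is generic. There is $c>0$ such that, for every $Q$, a section of $\cO^{++}/I_Q\cO^{++}$ on $\cT$ of valuation $\geq Q$ at $x_0$ has valuation $\geq cQ$ everywhere.
\end{lem}
\begin{proof}
Normalize $\sum\ell_i=d$. Choose a convex polytope $\Omega\subset\mathbb S$ whose interior contains a compact set $\Omega_0\ni(1,\dots,1)$ surjecting onto $\mathbb S/\Sigma$. There is $c_1>0$ such that every concave function $u\geq0$ on $\Omega$ satisfies $u\geq c_1u(1,\dots,1)$ on $\Omega_0$. For a function $f$ over $\Omega$, the Gauss valuation $v_\ell(f)$ is concave in $\ell$, and it bounds from below the valuation of $f$ at all points over $\ell$. Over $\Omega$ this normalization of valuations is comparable to $\val$.

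Taking $u=v_\ell(\delta)$ for $\delta\in R$ gives the first assertion. For the second, choose $\beta>0$ with $I_1\subset T_1^\beta\cO^+$ over $\Omega$. Represent the section by a function $f$ modulo $T_1^{\beta Q}$, and take $u=\min(v_\ell(f),\beta Q\ell_1)$.
\end{proof}

Put $\cS=(L_Y/\m_{L_Y})^{\otimes d}$ and $\cS'=(L_Y/\cO_{L_Y})^{\otimes d}$, and let $\cS_0$ be the kernel of $\cS\to\cS'$. The ring $R$ acts on these through $\mu^*$.

\begin{lem}\label{lem:toric}
\begin{enumerate}
\item $H^{d-1-i}(\cT,\Ob)=H_i(\Sigma,\cS)$, equivariantly for $W^d\rtimes S_d$ up to the sign character.
\item $\cS_0$ is $N$-trivial and $\cS'$ is free over $k[\Sigma]$. Hence the cone of $R\Gamma(\cT,\Ob)[d-1]\to\cS'_\Sigma$ has $N$-trivial cohomology.
\item $\cS'_\Sigma$ has no nonzero null submodule.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The derived direct image of $\Ob$ on $\mathbb S$ is the sum, over the monomials $T^\alpha$, of the constant sheaves on the closed sets $\{\langle\alpha,\ell\rangle\leq0\}$. Such a set is all of $\mathbb S$ if all $\alpha_i\le 0$. Otherwise it is empty or a closed half-space, and has no compactly supported cohomology. So cup product with the fundamental class of $\mathbb S$ gives $\cS[1-d]\cong R\Gamma_c(Y^d,\Ob)$. Now take $\Sigma$-homology.

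(ii) For $\delta\in\n$ the series $\mu^*\delta$ is $\Sigma$-invariant, has no constant term, and has finitely many monomials of bounded degree. So each of its monomials involves all the $T_i$, and it kills $\cS_0$. The group $\Sigma$ permutes the monomials of $\cS'$ freely.

(iii) Identify $\cS'_\Sigma$ with the $\Sigma$-invariant sums $f=\sum f_\alpha T^{-\alpha}$, all $\alpha_i>0$, supported on finitely many orbits. For $f\neq0$ choose $\alpha_0$ in the support with maximal product of coordinates. Only finitely many $\alpha$ in the support satisfy $\alpha\geq\alpha_0/2$ coordinatewise. So for small $\beta\ge 0$ the only one with $\alpha\geq\alpha_0-\beta$ is $\alpha_0$. If $\ord\delta$ is small, $\mu^*\delta$ contains such a monomial $T^\beta$ by Lemma \ref{lem:harnack}. Then $T^{\beta-\alpha_0}$ occurs in $\delta f$.
\end{proof}

\subsection{The discriminant}

We show that $\Delta$ behaves like a pluripolar set.

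\begin{prop}\label{prop:delta}
Let $x\in U$ be of rank one, $C\geq1$ an integer and $\epsilon>0$. There is $\delta\in\n$ with $\val_x\delta\leq\epsilon$ and $|\delta|\leq|I_1|^C$ on $\Delta$.
\end{prop}
\begin{proof}
We take $Y=Y_0$ and lift $x$ to $\tilde x\in Y^{(d)}$. Let $q$ be the order of the residue field of $K$.

\textbf{Step 1.} We construct such a function on $Y^d$. Choose $b>0$ so small that $g_0=(T_1\cdots T_d)^b$ has valuation $\leq\epsilon$ at $\tilde x$. By compactness of $\cT$, the valuation of $I_1$ is comparable to $(\prod\ell_i)^{1/d}$. Hence $\val g_0>C$ outside a quasi-compact subset of $Y^d$. On the diagonals of this subset we have $T_j=\gamma T_i$ with $\gamma$ in a fixed finite union $\mathcal C$ of cosets of $\cO_K^\times$. Put
\[h_n=\prod_{i\neq j}\ \prod_{\gamma\in\mathcal C/(1+\m_K^n)}(T_j-\gamma T_i).\]
Its valuation at $\tilde x$ is $O(q^n)$. For $\gamma\in1+\m_K^m$ the series $\gamma T-T$ is divisible by $T^{q^m}$. Summing over $m<n$, the valuation of $h_n$ at the diagonal points above is at least a constant times $nq^n$. So a suitable $g=g_0h_n^{1/p^e}$ has $\val_{\tilde x}g\leq2\epsilon$, and $\val g>C$ on all diagonals.

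\textbf{Step 2.} Consider the $\Gamma$-invariant function
\[\theta=\max\big(|I_1|^C,\ \max_{\gamma\in\Gamma}|\gamma^*g|\big).\]
On a quasi-compact open set this is a finite maximum, because of the factor $g_0$ and continuity in $\gamma$. So $\theta$ is locally the absolute value of a unit. Since $\mu$ is quasi-pro-\'etale, at each point of $Z$ a power of $\theta$ equals $|f|$ for some $f$ in some $k[\![N_1]\!][1/X_j]$. This equality holds on an open subset of $\cT$, hence of $Z$.

The space $|Z|$ is the limit of the closed fibres of the blow-ups of $k[\![N_1]\!]$ in open ideals $\mathfrak a$. It follows that $\theta^n=|\mathcal I|$ for some $n$ and some invertible ideal $\mathcal I$ on such a blow-up.

\textbf{Step 3.} The sheaf $\mathcal I$ is nef on the closed fibre. Indeed, let $E$ be an integral curve in that fibre. Choose a rank one point of $Y^d$ centred at the generic point of $E$, with residue field $\kappa\supset k(E)$. One of the functions $f$ defining $\theta$ has $|f|=\theta$ at this point, and $|f|\leq\theta$ at all its specializations. Suppose $\deg\mathcal I|_E<0$, and take a nonzero section $s$ of some $\mathcal I^{-m}|_E$ having a zero. Then $f^{nm}s\in\kappa^\times$ lies in every valuation ring of $\kappa/k$, and in the maximal ideal of one of them. This is impossible.

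By Kleiman's criterion $\mathcal I^m\mathfrak a$ is relatively ample for all $m$. So there are $l$ and $\delta_0\in k[\![N_1]\!]$ with $|\delta_0|\leq(\theta^{nm}|\mathfrak a|)^l$ everywhere and equality at $x$. Put $\delta=\delta_0^{1/p^e}$, where $p^e\leq nml<p^{e+1}$. Then $|\delta|\leq\theta$, which equals $|I_1|^C$ on $\Delta$. Also $\val_x\delta\leq p(2\epsilon+\val_x(\mathfrak a)/nm)$. Take $m$ large and rescale $\epsilon$.
\end{proof}

Say that a representation of $N$ is \emph{supported on $\Delta$} if, for each vector, there is $C$ such that the vector is killed by all $\delta\in\n$ with $|\delta|\leq|I_1|^C$ on $\Delta$. As $R$ is perfect, these form a Serre subcategory. It contains the $N$-trivial representations. It also contains $H^i(\Delta,\mathcal M)$ for each sheaf $\mathcal M$ of torsion $\cO^+$-modules on $|Z|$, since cohomology on the spectral space $\Delta$ commutes with filtered colimits.

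\begin{cor}\label{cor:delta}
Let $M$ be supported on $\Delta$. Then $M$ is null, $J(M)|_U=0$, and there are $\delta$ of arbitrarily small order that kill all of $M[I_1]$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:delta}, for $x\in U$ each vector of $M$, hence each class in $J_x(M)$, is killed by elements with $\val_x$ arbitrarily small. Since $\ord\leq\val_x$, the first two assertions follow. The cohomology sheaves of $R\Hom_R(R/I_1,J(M))$ therefore live on $\Delta$, are killed by $I_1\cO^+$, and lie in degrees $[0,2d]$. If $|\delta|\leq|I_1|$ on $\Delta$, then $\delta^{2d+1}$ kills its hypercohomology. By Proposition \ref{prop:J}(i), $\delta^{2d+2}$ kills $M[I_1]$.
\end{proof}

\section{The functor $\Phi$}\label{sec:Phi}

We attach representations of $P$ to representations of $\bG_d$ and compare their subobjects. \emph{From now on $p>\max\{2,d\}$.}

\subsection{Construction}

We define $\Phi$ and determine its null subrepresentations and quotients.

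Let $V$ be a finite-dimensional smooth representation of $\bG_d$. Choose $K'$ and $\sigma$ so that $W^d\rtimes S_d$ acts on $V$ and $\Sigma$ acts trivially. Then $V$ is a local system on the qcqs stack $[Y^d/\Gamma]$, which does not depend on $K'$. Let $\cF(V)$ be the derived direct image of $V\otimes\Ob$ on $|Z|$. Put
\[R\Phi(V)=R\Gamma(Z,\cF(V))[d-1],\qquad\Phi(V)=H^0R\Phi(V),\qquad\Phib(V)=\Phi(V)/\Phi(V)^N .\]
The group $N$ acts through $R$, and $K^\times$ acts as $(W^d\rtimes S_d)/\Gamma$. We extend these functors to all smooth $V$ by filtered colimits.

\begin{prop}\label{prop:Phi}
\begin{enumerate}
\item $\cF(V)$ is a sheaf, exact in $V$, and $J(\Phi(V))=\cF(V)$.
\item $\Phi$ is right exact, it is exact modulo $N$-trivial representations, and $\Phi(V)=\Phi(V)\otimes_R\n$.
\item $\Phib(V)$ has no nonzero null subrepresentation or quotient. For $V$ finite-dimensional it embeds in $V\otimes\cS'_\Sigma$.
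\end{enumerate}
\end{prop}
\begin{proof}
We may assume $V$ finite-dimensional. A geometric fibre of $[Y^d/\Gamma]\to Z$ is the classifying stack of a group of order prime to $p$. By Lemma \ref{lem:kunneth}, $\cF(V)$ is a sheaf, exact in $V$, and $J(R\Phi(V))=\cF(V)$.

The spectral space $|Z|$ has cohomological dimension $\le d-1$ \cite[Tag 0A3G]{St}, so $R\Phi(V)$ lies in degrees $\leq0$. Also $R\Phi(V)\Lot_Rk=0$. Lemma \ref{lem:toric} gives a spectral sequence
\begin{equation}\label{eq:ss}
H^i\big(\Gamma/\Sigma,V\otimes H_j(\Sigma,\cS)\big)\Longrightarrow H^{i-j}R\Phi(V).
\end{equation}
It shows that the cohomology in negative degrees is $N$-trivial. This proves (i) and (ii). It also gives a map $\Phi(V)\to V\otimes\cS'_\Sigma$ with $N$-trivial kernel. By Lemma \ref{lem:toric}(iii) this kernel is $\Phi(V)^N$, and $\Phib(V)$ has no null subrepresentation.

Let $M$ be a null quotient of $\Phi(V)$. By Proposition \ref{prop:J}(ii) the map $\cF(V)\to J(M)$ is zero in the derived category. By Proposition \ref{prop:J}(i) the surjection $\Phi(V)\otimes\n\to M\otimes\n$ is zero. So $M=\n M=0$.
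\end{proof}

\begin{lem}\label{lem:inv}
Let $V$ be finite-dimensional.
\begin{enumerate}
\item Suppose $V|_{\Gal_K^d}$ is a sum of characters $\eta_1\boxtimes\dots\boxtimes\eta_d$ with all $\eta_j$ in a set $\Xi$. Then every irreducible subquotient of $\Phi(V)^N$ is a character in $\Xi$.
\item If $V=\eta^{\boxtimes d}$ with $\eta$ irreducible of dimension $2$, then $\Phi(V)^N=0$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:ss}, $\Phi(V)^N$ is filtered by subquotients of the groups $H^i(\Gamma/\Sigma,V\otimes H_i(\Sigma,\cS_0))$. Since $p>d$ we may replace $\Gamma$ by $\Gamma\cap W^d$. The line $k\subset L_Y/\m_{L_Y}$ induces a filtration of $\cS_0$ such that on each graded piece some slot acts trivially.

In (i) take $W=K^\times$. That slot surjects onto $K^\times$, and acts on the cohomology of the piece through $V$ alone. In (ii) let $K'$ be the splitting field of $\eta$, whose degree is prime to $p$. In that slot, $\ker(a)$ is a finite normal subgroup of order prime to $p$ with no invariants in $V$. So the cohomology of the piece vanishes.
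\end{proof}

\subsection{Subrepresentations}

We recover a representation of $P$, and its subrepresentations, from the restriction of $J$ to $U$.

\begin{prop}\label{prop:sub}
Let $\Pi$ be a representation of $P$, defined over a finite field and injective over every $N_Q$, whose finitely generated subrepresentations have finite rank. Let $V$ be a smooth representation of $\bG_d$, viewed as a $K^\times$-equivariant sheaf on $U$. Suppose given an equivariant isomorphism $J(\Pi)|_U\cong V\otimes\Ob$ under which $V$ is the $k$-span of the $\varphi$-invariants. Let $\Pi_0$ be the largest null subrepresentation of $\Pi$.
\begin{enumerate}
\item $\Pi_0$ is supported on $\Delta$, and $\Pi/\Pi_0\cong\Phib(V)$.
\item $V'\mapsto\Phib(V')$ is a bijection from the subrepresentations of $V$ onto the subrepresentations $A\subset\Pi/\Pi_0$ with $A=\n A$.
\item Null subquotients of $\Pi/\Pi_0$ are $N$-trivial. If $V''$ is an irreducible subquotient of $V$, then $\Phib(V'')$ is irreducible.
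\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $j:U\to Z$ be the inclusion. The sheaf $j_!j^*\cF(V)$ maps to both $J(\Pi)$ and $\cF(V)$. By Proposition \ref{prop:J}(i) we get maps
\[\Pi\longleftarrow H^{d-1}(Z,j_!j^*\cF(V))\longrightarrow\Phib(V)\]
whose kernels and cokernels are supported on $\Delta$, hence null. Both are surjective, by Lemma \ref{lem:null}(ii) and Proposition \ref{prop:Phi}(iii). The kernel of the second is the largest null subrepresentation. This proves (i). The resulting map $J(\Pi)\to\cF(V)$ is the given one on $U$, because multiplication $R\Gamma(Z,\mathcal M)\Lot_R\cO^{++}\to\mathcal M$ is natural in $\mathcal M$.

(ii) The map is injective because $J$ recovers $V'$. For surjectivity it suffices to treat the image $\overline A$ of a finitely generated $A\subset\Pi$. This $A$ is defined over a finite field, and $\overline A\subset\Phib(V_1)$ with $V_1\subset V$ finite-dimensional. Choose $Y$ and $\Sigma$ for $V_1$, and a geometric point $x$ over $x_0$. Then $V_x(A)\subset V_1$.

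\textbf{Step 1.} Let $e^*$ be a linear form on $V_1$ killing $V_x(A)$. We claim that the composite $f:A\to V_1\otimes\cS'_\Sigma\to\cS'_\Sigma$ given by $e^*$ is zero.

Put $\mathcal M_Q=\cO^{++}\Lot_RR/I_Q$ on $\cT$. By Lemma \ref{lem:toric}(ii) there is a map $H^0(\cT,\mathcal M_Q)\to\cS'_\Sigma[I_Q]$ with $N$-trivial kernel and cokernel. Under it, reduction from $Q$ to $Q'$ corresponds to $\nu_{Q,Q'}$.

Let $v\in A[I_{Q'}]$ and let $Q$ be large. By Lemma \ref{lem:rank}(i), for suitable $\delta$ of arbitrarily small order we have $\delta v=\nu_{Q,Q'}v'$, where $v'\in A[I_Q]$ and $f(v')$ lifts to $s\in H^0(\cT,\mathcal M_Q)$. The value of $s$ at $x$ is the image of $v'$ under $e^*:J_x(A)[I_Q]\to\Ob[I_Q]$, so it is almost zero. By Lemma \ref{lem:harnack}, $s$ maps to zero in $\cO^{++}/I_{Q_1}\cO^{++}$ for $Q_1<cQ$.

The reduction $\mathcal M_{Q_1}\to\mathcal M_{Q_1/p}$ is zero on homology sheaves of positive degree. Indeed, where $X_j$ generates $I_1\cO^+$, these are generated by products of the Koszul cycles $e_i-(X_i/X_j)^{Q_1}e_j$. Such a cycle maps to $X_i^{Q_1-Q_1/p}$ times a cycle. By the hypercohomology spectral sequence, $s$ therefore maps to zero in $H^0(\cT,\mathcal M_{Q_1/p^d})$. For $Q$ large we can take $Q_1/p^d\geq Q'$, so $\delta f(v)=0$. Lemma \ref{lem:toric}(iii) gives $f(v)=0$.

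\textbf{Step 2.} The group $W^d\rtimes S_d$ acts on $\Phib(V_1)\subset V_1\otimes\cS'_\Sigma$ through $K^\times$, which preserves $\overline A$. So all translates of $e^*$ kill $\overline A$. Let $V'$ be the largest subrepresentation contained in $V_x(A)$. Then $\overline A$ maps to zero in $\Phib(V_1/V')$, so $\n\overline A\subset\Phib(V')$ by Proposition \ref{prop:Phi}(ii). Applying $J_x$ gives $V_x(A)=V'$.

If $A'\supset A$ is finitely generated with image in $\overline A+\Phib(V')$, then $V_x(A')=V'$ as well. So $A'/A$ is null by Proposition \ref{prop:generic}. Hence $\Phib(V')/\n\overline A$ is null, and therefore zero.

(iii) Two subrepresentations with null quotient have the same $J_x$ for generic $x$, hence the same $V'$. So the quotient is $N$-trivial. By (ii) and exactness, $\Phib(V'')$ is simple modulo $N$-trivial representations. It has no $N$-trivial subrepresentation or quotient, so it is irreducible.
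\end{proof}

\subsection{From $P$ to $\GL_2(K)$}

We prove a variant of Pa\v sk\=unas's results \cite{Pas} on restriction to the Borel subgroup $B$.

\begin{lem}\label{lem:PG}
Let $\Pi$ be an admissible representation of $G$ with a central character, and let $A\subset\Pi$ be $P$-stable. If $A$ is null, it is $G$-stable. If $A$ has finite rank, it has finite codimension in a $G$-subrepresentation.
\end{lem}
\begin{proof}
The kernel of $\Pi\to\Ind_B^G(\Pi/A)$ is the largest $G$-stable subspace of $A$, and we may assume it is zero. Elements of $A$ give functions vanishing on $B$, so $A\subset C_c^\infty(N,\Pi/A)$. If $A$ is null, it follows that $A=0$.

Suppose $A\neq0$. A nonzero vector supported on $N_Q$ generates an $N_Q$-invariant one, so $A$ contains some $v=1_{N_Q}\otimes m\neq 0$. The Hecke operator $\sum_{n\in N_Q/\varpi_KN_Q}n\,\mathrm{diag}(\varpi_K,1)$ replaces $m$ by $\mathrm{diag}(1,\varpi_K)m$. By the Iwahori decomposition, all iterates of $v$ under it are fixed by one open subgroup. By admissibility, the diagonal torus translates of $m$ span a finite-dimensional space $M$. This space is fixed by $N$, and $C^\infty_c(N,M)\subset A$. So $\Pi_1=\Pi\cap\Ind_B^GM$ meets $A$ in a subspace of finite codimension in $\Pi_1$. Passing to $\Pi/\Pi_1$ lowers $\rk A$ by at least $1$, and we conclude by induction.
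\end{proof}

\section{The cohomology of Shimura curves}\label{sec:global}

We compute $J$ of the cohomology of Shimura curves on $U$.

\subsection{The global setup}

We collect the global inputs and derive an exact sequence from them.

Let $\Sh=\varprojlim_{\mathsf U_\p}\Sh_{\mathsf U^\p\mathsf U_\p}$ and $\widetilde H=H^1(\Sh_{\overline F},k)$. The representation $\rbar$ determines a maximal ideal $\m$ of the prime-to-$p$ Hecke algebra and a character $\zeta$ of the centre. Let $H$ be the $\zeta$-eigenspace in $\widetilde H_\m$. These objects are defined over a finite field $\F$. Let $\TT$ be the completed Hecke algebra of $H$ over $\F$. It is a noetherian local ring carrying a deformation $r_\TT$ of $\rbar$.

We use two standard consequences of the irreducibility of $\rbar$ (see \cite[\S4]{BDJ}, \cite[\S5]{LT}, \cite{New}). First,
\[H=r_\TT\otimes_\TT\Pi,\qquad\pi=\Pi[\m],\]
for an admissible representation $\Pi=\bigcup\Pi[\m^n]$ of $G$. Second, $H^0$ and $H^2$ of the curves vanish after localization at $\m$, so $\Pi$ is injective over a small uniform open subgroup $G_0\subset\SL_2(\cO_K)$. By conjugation it is injective over every $N_Q$.

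\begin{thm}[Sorgdrager, Zhao]\label{thm:GK}
For $p>2$, every infinite-dimensional subquotient of $\pi$ has Gelfand--Kirillov dimension $d$.
\end{thm}

Indeed, $\pi$ satisfies the Casimir annihilation condition by \cite[proof of Thm.~5.3.1]{Sor}. This condition passes to subquotients, and \cite[Thm.~1.1]{Zhao} applies; see \cite[\S\S1--2]{DLLM}. By Lemma \ref{lem:GK}, each $\Pi[\m^n]$ has finite rank.

By \cite[Thm.~I]{DHKZ}, a Shimura variety of abelian type at infinite level is the fibre product of its flag variety with an Igusa stack, over the stack of bundles on the Fargues--Fontaine curve. The prime-to-$p$ ad\`elic group acts through the Igusa stack. The $p$-adic group and the Frobenius act through the flag variety alone \cite[Def.~5.4]{Kim}.

We use this as follows. Pull the Igusa stack back to the trivial bundle at the other places above $p$. This gives a stack $\mathcal I$ over the stack $\mathrm{Bun}_2$ of rank $2$ bundles on the curve of $K$. For a v-sheaf $\mathcal Y\to\mathrm{Bun}_2$ let $\mathcal Y^\natural$ be the quotient sheaf $(\mathcal I\times_{\mathrm{Bun}_2}\mathcal Y)/\mathsf U^\p$. Then for $y:S\to\Div^1$, with untilt $S^\sharp$, we have
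\[\Sh_S=(\mathbb P^1_{S^\sharp})^\natural .\]
Here a line is sent to the subsheaf of $\cO^2$ of sections whose value at $y$ lies in that line. (The opposite convention reduces to this one by dualizing bundles, which twists $\pi$ by a character.)

Let $\mathcal P$ be the sheaf of extensions $0\to\cO(-1)\to\,?\to\cO\to0$, and put
\[\cX=\mathcal P^\natural,\qquad\Ig=\{\cO\oplus\cO(-1)\}^\natural,\qquad\cG=\BC(\cO(1)).\]
These do not depend on $y$. The group $K^\times=\mathrm{Aut}(\cO(-1))$ acts on $\cX$, and $\cG\rtimes(K^\times)^2$ acts on $\Ig$.

Now lift $y$ to $\overline Y$, and use $t=t_y$ to identify $\cO(-y)$ with $\cO(-1)$. The bundle attached to $z\in\mathbb A^1$ is an extension of $\cO$ by $\cO(-y)$. Its class is the image of $z$ in the exact sequence
\[0\to K\to\mathbb A^1_{S^\sharp}\to H^1(\cO(-1))\to0 .\]
The bundle attached to $\infty$ is $\cO\oplus\cO(-y)$. Hence the part of $\Sh_S$ over $\mathbb A^1$ is an $N$-torsor over $\cX_S$. The fibre over $\infty$ is the qcqs space $\Ig_S$, on which $N$ acts through $Kt\subset\cG(S)$.

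For $x'\in\BC(\cK(1))(S)$, push the universal extension out along $x':\cO(-1)\to\cK$. Its splittings form a $\BC(\cK)$-torsor, and $\tr$ turns this into a $(1+\cO^{++})$-torsor. Let $\Ob(x')$ be the corresponding twist of $\Ob$ on $\cX_S$. We choose the sign so that $\Ob(tx)$ is the twist by $\psi_x^{-1}$ along the $N$-torsor above. Put
\[\cE(x')=H^1_c(\cX_S,\Ob(x')),\]
with supports in closures of quasi-compact open subsets. This is $K^\times$-equivariant in $x'$, and \emph{it does not involve $y$}.

Let $x\in Z(S)$. The translates under $N/N_Q$ of the closure of the disc $|z|\leq|Q|_p$ are disjoint. So the preimages of these discs, modulo $N_Q$, exhaust $\cX_S$ as $Q\to0$. Their complements shrink to $\Ig_S$. Take the colimit under corestriction of the excision triangles on $[\Sh_S/N_Q]$. By \eqref{eq:cores} we obtain a triangle
\[R\Gamma_c(\cX_S,\Ob(tx))\to J_x(\widetilde H)[-1]\to\mathcal B(t,x),\]
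where $\mathcal B(t,x)=(R\Gamma(\Ig_S,\Ob)\otimes\psi_x^{-1})\Lot_Rk[-d]$. For the middle term we have used the primitive comparison theorem \cite[Thm.~5.1]{pH}, Lemma \ref{lem:kunneth}, and the fact that $H^0$ and $H^2$ of $\Sh_{\overline F}$ are $N$-trivial. In degree $1$ we get an exact sequence
\begin{equation}\label{eq:seq}
\cE(tx)\xrightarrow{\ \beta\ }H^0J_x(\widetilde H)\xrightarrow{\ b\ }H^1\mathcal B(t,x).
\end{equation}
It respects the Hecke operators, the centre and $\varphi$. The map $b$ is $K^\times$-equivariant, and $\beta$ becomes so after twisting its target by $\omega_N$.

\subsection{The fibre at infinity}

We prove an analogue of the Shintani--Casselman--Shalika recursion.

\begin{prop}\label{prop:inf}
\begin{enumerate}
\item If the section $x$ does not vanish anywhere on the divisor of $t$, then $\mathcal B(t,x)=0$. Hence $\beta$ is an isomorphism.
\item Let $x''$ be a nowhere zero point of $\BC(\cK(-1))$ and $t,t'\in Y_0(S)$. Twist $R\Gamma(\Ig_S,\Ob)$ by the inverse of the character $u\mapsto\tr(ux'')$ of $\cG$. Then the natural maps from its $Kt$-homology and its $Kt'$-homology to its $(Kt\times Kt')$-homology are isomorphisms. Thus $\mathcal B(t,tx'')\cong\mathcal B(t',t'x'')$ canonically.
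\end{enumerate}
\end{prop}
\begin{proof}
Both statements can be checked at a geometric point $S=\Spa L$, with untilt $C$. By d\'evissage we replace $\Ob$ by $\cO^{++}/\varpi$, where $\varpi^\sharp=p$. Let $M$ be a cohomology group of the resulting complex $\mathcal B$. The group $\cG_L$ is a perfectoid open disc, and $\cG_L/Kt=\mathbb A^1_C$. Let $\cG_0$ be the smallest closed ball around $0$ containing $t$, and $\cG_r=p^{-r}\cG_0$.

The action of $\cG$ on $\Ig$ commutes with $N$. By Lemma \ref{lem:kunneth}, each $m\in M$ therefore has an orbit map $c\in M\otimes\cO^+(\cG_r)$ for every $r$, with $c(0)=m$. A group acts trivially on its own homology, so
\[c(u+nt)=\psi_x(n)\,c(u)\qquad(n\in p^{-r}\cO_K).\]

\textbf{Step 1.} We prove (ii). After the twist, $c$ is a section of $M\otimes\cO^+/\varpi$ on the v-site of $\mathbb A^1_C$. We claim it is constant. Choose $z_0$ large and restrict to the circle $|\xi|=1$, where $\xi=1-z/z_0$. On the perfectoid toric cover $c=\sum m_\alpha\xi^\alpha$ with $\alpha\in\Z[1/p]$. By Galois invariance, $m_\alpha$ is killed by $\zeta_{p^n}-1$ if $\alpha$ has denominator $p^n>1$. Where $|\xi-1|\leq|p|^2$, every $p^n$-th root of $\xi$ is within $|\zeta_{p^n}-1|$ of $1$. So $c=\sum m_\alpha$ on the disc $|z|\leq|p^2z_0|$, and the claim follows. Thus $Kt'$ acts trivially on $M$. As $k\Lot_Rk=k$, (ii) follows.

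\textbf{Step 2.} For (i), suppose $M\neq0$ and pick $m$ with $\varpi^\epsilon m\neq0$ for some $\epsilon>0$. Write $M$ as a colimit of finite sums of cyclic modules, and take a suitable coordinate of $c$. For each $r$ this gives a nonzero $f\in\cO(\cG_r)$ with
\[\|f(\cdot+nt)-\psi_x(n)f\|\leq|\varpi|^\epsilon\|f\|\qquad(n\in p^{-r}\cO_K)\]
for the Gauss norm. The function $f_r(u)=f(p^{-r}u)^{p^r}$ on $\cG_0$ satisfies the same inequality with $|\varpi|^{\epsilon p^r}$, for $n\in\cO_K$.

The Gauss point of $\cG_0$ lies over a point of type $2$ of $\mathbb A^1_C$. The residue field $\cH$ of this point is the completion of $C(\xi)$ for the Gauss norm, where $z=c_0+c_1\xi$. The torsor $\cG_L\to\mathbb A^1_C$ gives a homomorphism $n:\Gal_\cH\to\cO_K$. We consider cocycles of $\Gal_\cH$ with values in the completed algebraic closure of $\cH$.

The class of $f_r^\sharp$ modulo principal units is Galois-invariant. Invariant elements of the residue field are purely inseparable over that of $\cH$. So a $p$-power of $f_r^\sharp$ is an element of $\cH^\times$ times a principal unit, and $\gamma\mapsto\log(\gamma f_r^\sharp/f_r^\sharp)$ is a coboundary. Letting $r\to\infty$, we find that the cocycle
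\[\log\psi_x(n)^\sharp=\sum_{\tau:K\to C}\tau(n)\,x(y_\tau)\]
is a uniform limit of coboundaries. Here the $y_\tau$ are the $d$ points of the curve of $K$ lying over the same point of the curve of $\Q_p$ as $y=y_{\rm id}$.

\textbf{Step 3.} For $\tau\neq\rm id$, the cocycle $\tau(n)$ is the coboundary of the function $u(y_\tau)/t(y_\tau)$. Since $x(y)\neq0$, the cocycle $n$ itself is a uniform limit of coboundaries.

The tautological section $u$ lifts $z$ to $B_{\rm dR}^+/\mathrm{Fil}^2$, and its coboundary is $nt$. Another lift is $\tilde c_0+\tilde c_1[\xi^\flat]$. Hence $n$ is cohomologous to a nonzero constant times $\xi\kappa$, where $\kappa$ is the Kummer character of $\xi$. Suppose $\xi\kappa$ is close to the coboundary of $g$. By Ax--Sen--Tate we may move $g$ slightly into the completion of $\cH(\xi^{1/p^\infty})$. The normalized trace to $\cH$ is bounded, kills the coboundary of $g$, and fixes $\xi\kappa$. So $\xi\kappa$ is arbitrarily small, a contradiction.
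\end{proof}

\subsection{Symmetry}

We show that the Galois action on $H$ is one of $d+1$ symmetric slots.

\begin{prop}\label{prop:sym}
There is a smooth representation $V=\bigcup V[\m^n]$ of $\bG_d$ with an action of $\TT$ such that $(\Pi,V)$ satisfies the hypotheses of Proposition \ref{prop:sub}, $\TT$-equivariantly, and each $V[\m^n]$ is finite-dimensional. Moreover, for $\rho_0$ equal to $\rhobar$ or its dual according to conventions:
\begin{enumerate}
\item the action of $\Gal_K\times\bG_d$ on $E=\rho_0\boxtimes(V[\m]\otimes\omega_N^{\boxtimes d})$ extends to $\bG_{d+1}$, with slots numbered $0,\dots,d$;
\item if $s$ is the transposition $(0\,1)$, then $(w,w,1,\dots,1)$ acts on $E/E^{s=1}$ by the scalar $(\zeta\omega_N)(a(w))$ for all $w$ in the Weil group.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1.} Let $\cE_H\subset\cE$ be the part on which $\m$ acts locally nilpotently and the centre acts by $\zeta$. Write $t_i=t_{y_i}$. On $\overline Y^{(d+1)}$, Proposition \ref{prop:inf}(i) applied with $y=y_i$ gives isomorphisms
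\[\beta_i:\cE_H(t_0\cdots t_d)\xrightarrow{\ \sim\ }J_{t_0\cdots\widehat{t_i}\cdots t_d}(H).\]
Replacing one point at a time, we find that the two pullbacks of $J(H)$ to $\overline Y^{(2d)}$ are isomorphic, compatibly with $\varphi$ and $\TT$.

At a generic point $x\in U$ we have $J_x(H)=V_x(H)\otimes\Ob$, by Proposition \ref{prop:generic} applied to each $H[\m^n]$. Fix the last $d$ points over $x$. We see that $J(H)$ is v-locally on $U$ isomorphic to $V_x(H)\otimes\Ob$. So $\mathcal V=J(H)^{\varphi=1}$ is a union of finite $\F$-local systems $\mathcal V[\m^n]$, and $J(H)|_U=\mathcal V\otimes\Ob$.

Choose $K'$ such that $\Gal_{K'}$ acts trivially on $H[\m^n]$. On $\m^n$-torsion the isomorphisms above descend from $\overline Y$ to $Y$. By Lemma \ref{lem:conn}, $\mathcal V[\m^n]$ is constant on the connected space $Y^{(d)}$. The same holds for the direct summand $\Pi$ of $H$. Let $V$ be the union over $n$ of the sections of $J(\Pi)^{\varphi=1}[\m^n]\otimes_\F k$ on $Y^{(d)}$, with its action of $W^d\rtimes S_d$.

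\textbf{Step 2.} By $\beta_0$, the sheaf $\cE_H^{\varphi=1}[\m^n]$ is constant on $Y^{(d+1)}$. It depends $K^\times$-equivariantly on the product $t_0\cdots t_d$, so $W^{d+1}\rtimes S_{d+1}$ acts on its sections. Under $\beta_0$, the subgroup $W^d\rtimes S_d$ acts as on $\mathcal V$, twisted by $\omega_N$.

The space $\Sh_S$ depends only on the image of $y_0$ in $\Div^1$. Replacing $y_0$ by $wy_0$ changes the identification of its cohomology with $\widetilde H\otimes\Ob$ by the Galois action of $w$. It changes the identification with $\cX_S$ by the element of $K^\times$ that rescales $t_0$. So slot $0$ acts by the Galois action on $H$. This proves (i). As all slots are conjugate, it also shows that each acts on $V[\m^n]$ through a finite Galois group.

\textbf{Step 3.} Now let $y_0=y_1=y$ with $(y,y_2,\dots,y_d)\in Y^{(d)}$. Put $t=t_y$ and $x''=t_2\cdots t_d$. A $\varphi$-invariant $e\in E$ gives a section of $J(H)$, and so a class $b(e)\in H^1\mathcal B(t,tx'')$. We claim that $se=e$ if $b(e)$ vanishes at one geometric point.

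At that point $e$ lifts to $\tilde e\in\cE(t^2x'')$ by \eqref{eq:seq}, and $\beta_0=\beta_1$ there. The class $\tilde e$ and the equalities $\beta_0\tilde e=e$ and $\beta_1\tilde e=e$ spread to an \'etale neighbourhood in $\overline Y^{d+1}$. This neighbourhood meets $\overline Y^{(d+1)}$, where the two equalities say that $se=e$.

\textbf{Step 4.} Fix $y_2,\dots,y_d$ and an auxiliary $t'$ over $\Spa L$. Let $y$ vary in the connected open subset of $Y_L$ where it avoids the orbits of the $y_j$. Put $B_0=H^1\mathcal B(t',t'x'')$. By Proposition \ref{prop:inf}(ii), over a connected affinoid $S$ of this subset $b(e)$ is a $\varphi$-invariant element of $B_0\otimes_{\cO_L}\cO^+(S)$. We claim it lies in $B_0$.

Being torsion and $\varphi$-invariant, it is killed by $\m_L$. The space $S$ is the perfection of a reduced classical affinoid. So $\cO^+(S)$ is the completed union of topologically free $\cO_L$-modules, with flat cokernels. Hence $b(e)\in B_0[\m_L]\otimes_\kappa\widetilde S$, where $\kappa=\cO_L/\m_L$ and $\widetilde S=\cO^+(S)/\m_L$. The smallest subspace $B_1\subset B_0[\m_L]$ with $b(e)\in B_1\otimes\widetilde S$ is finite-dimensional and $\varphi$-stable, so it has a basis of $\varphi$-invariants. The coordinates of $b(e)$ in this basis are Frobenius-invariant elements of the connected ring $\widetilde S$, hence constants. So $b(e)$ is independent of $y$.

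\textbf{Step 5.} Compare $b$ at $y$ and at $wy$. Slot $1$ acts on $\Ig$ by $\mathrm{diag}(a(w),1)$. Slot $0$ changes the identification $\cO(-y)\cong\cO(-1)$, so it acts on $\Ig$ by some $\mathrm{diag}(1,*)$. Their product preserves the nontrivial character $u\mapsto\tr(ux'')$ of $\cG$. It is therefore the central element $a(w)$, which commutes with the isomorphisms of Proposition \ref{prop:inf}(ii). The centre acts on $H$ by $\zeta$. Taking the twist by $\omega_N$ into account, we get
\[b\big((w,w,1,\dots,1)e\big)=(\zeta\omega_N)(a(w))\,b(e)\]
in $B_0$. Step 3 now gives (ii).
\end{proof}

Note that $V[\m]\neq0$, because $\Pi\ne\Pi_0$ by Lemma \ref{lem:null}(ii).

\begin{cor}\label{cor:V}
Suppose $\rhobar^{\rm ss}$ is not scalar, and put $\eta=\rho_0\otimes\omega_N^{-1}$. Then $V[\m]\cong(\eta^{\boxtimes d})^{\oplus r}$ for some $r\geq1$, and $\det\rho_0=\zeta\omega_N$.
\end{cor}
\begin{proof}
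It suffices to show that $E\cong(\rho_0^{\boxtimes(d+1)})^{\oplus r}$. The first assertion then follows by Krull--Schmidt. The second follows by applying Proposition \ref{prop:sym}(ii) to $\bigwedge^2\rho_0$. By symmetry, $E$ is a direct sum of copies of $\rho_0$ for each slot.

Suppose $\mathrm{End}(\rho_0)=k$. Splitting off one slot at a time gives $E=\rho_0^{\boxtimes(d+1)}\otimes M$ for a representation $M$ of $S_{d+1}$. If $M^{s=-1}\neq0$, then $\mathrm{Sym}^2\rho_0$ is scalar by Proposition \ref{prop:sym}(ii), which is false. So $M$ is trivial.

Otherwise $\rho_0=\chi_1\oplus\chi_2$ with $\chi_1\neq\chi_2$. Then $E=\bigoplus E_I$, where $I$ is the set of slots acting by $\chi_2$. Adding $0$ to $I$ does not change $\dim E_I$, so by symmetry all $E_I$ have the same dimension $r$. The sets $I$ separating $0$ from $1$ show that the scalar in Proposition \ref{prop:sym}(ii) is $\chi_1\chi_2$. On the other $E_I$ the element $(w,w,1,\dots,1)$ acts by $\chi_1^2$ or $\chi_2^2$, so $s$ acts trivially there. Hence the stabilizer of each $I$ acts trivially on $E_I$, as required.
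\end{proof}

\section{Exact length}\label{sec:end}

We show that nothing of infinite dimension is lost on the discriminant, and deduce the main theorems.

\subsection{Null subrepresentations}

We compare two estimates for the growth of $\Pi_0$.

\begin{prop}\label{prop:nonull}
The largest null subrepresentation $\Pi_0$ of $\Pi$ is $N$-trivial.
\end{prop}
\begin{proof}
It is stable under $\TT$, and under $G$ by Lemma \ref{lem:PG}. It suffices to show that $\Pi_0[\m]$ is finite-dimensional, since then so is each $\Pi_0[\m^n]$. Put $G_n=G_0\cap(1+p^n\mathrm M_2(\cO_K))$. Below, $\dim$ of a representation of $G_0$ or of its dual means Gelfand--Kirillov dimension.

\textbf{Step 1.} We have $\dim\Pi_0<3d$. By Proposition \ref{prop:sub}(i) and Corollary \ref{cor:delta}, $\Pi_0[I_1]$ is killed by some $\delta$ of order $\leq\epsilon$. Its conjugate $\delta_n$ by $\mathrm{diag}(p^n,1)$ has order $\leq\epsilon p^n$. For large $n$ it lies in $k[\![N\cap G_0]\!]$ and kills $\Pi_0^{G_n}$. The module $\Pi^{G_n}$ is free over $k[G_0/G_n]$. So \eqref{eq:count} gives $\dim_k\Pi_0^{G_n}\leq\epsilon\dim_k\Pi^{G_n}$ for large $n$, and $\epsilon$ is arbitrary.

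\textbf{Step 2.} The ideal $\m$ contains a sequence $a_1,\dots,a_{2d}$ that is regular on $M=\Pi^\vee$. The module $M$ is finite free over the Auslander regular ring $k[\![G_0]\!]$. Suppose $a_1,\dots,a_i$ are given, with $i<2d$. Then $M_i=M/(a_1,\dots,a_i)$ is Cohen--Macaulay, so all its nonzero submodules have dimension $3d-i>d$. By the Artin--Rees lemma for centrally generated ideals, $M_i[\m]$ embeds in some $M_i/\m^n$. This has dimension $\leq d$ by Theorem \ref{thm:GK}. Hence $M_i[\m]=0$.

The maximal annihilators $\mathfrak q\subset\TT$ of nonzero elements of $M_i$ are prime. They are finite in number, because the sum of the submodules $M_i[\mathfrak q]$ is direct. Prime avoidance gives $a_{i+1}$.

\textbf{Step 3.} Put $\Pi^i=\Pi[a_1,\dots,a_i]$ and $\Pi^i_0=\Pi^i\cap\Pi_0$. The element $a_{i+1}$ is surjective on $\Pi^i$. By the snake lemma its cokernel on $\Pi_0^i$ is a subquotient of $\Pi/\Pi_0$. This cokernel is null, hence $N$-trivial by Proposition \ref{prop:sub}(iii), hence finite-dimensional. By additivity of multiplicities, $\dim\Pi_0^i\geq\dim\Pi_0^{i+1}+1$ whenever $\Pi_0^{i+1}$ is infinite-dimensional.

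If $\Pi_0[\m]$ were infinite-dimensional, Theorem \ref{thm:GK} would give $\dim\Pi_0^{2d}\geq d$. Then $\dim\Pi_0\geq3d$, contradicting Step 1.
\end{proof}

\subsection{Proof of the theorems}

We translate the structure of $V[\m]$ into that of $\pi$.

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Put $V(\pi)=V[\m]$. By Propositions \ref{prop:sub}(i) and \ref{prop:nonull}, $\Pi$ is $\TT$-equivariantly isomorphic to $\Phi(V)$ modulo $N$-trivial representations. By exactness the same holds for $\pi$ and $\Phi(V(\pi))$. By Proposition \ref{prop:sub}(ii), the subrepresentations of $V(\pi)$ correspond to the $P$-subrepresentations of $\pi$ modulo $N$-trivial ones. By Lemma \ref{lem:PG} each class contains a $G$-subrepresentation. Two $G$-subrepresentations lie in the same class exactly when they are commensurable. The last assertion is Corollary \ref{cor:V}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
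\textbf{Step 1.} We list the subrepresentations of $\eta^{\boxtimes d}$. If $\eta$ is irreducible, so is $\eta^{\boxtimes d}$. Otherwise let $\eta_1$ be a sub and $\eta_2\neq\eta_1$ the quotient. The restriction of $\eta^{\boxtimes d}$ to $\Gal_K^d$ is multiplicity free. Its constituents $\eta_I$ are indexed by the set $I$ of slots acting by $\eta_2$. Those with $|I|=i$ form an irreducible representation $V_i$ of $\bG_d$, of dimension $\binom di$, and the $V_i$ are distinct.

If $\eta$ is split, then $\eta^{\boxtimes d}=\bigoplus V_i$. If it is nonsplit, then for $j\in I$ a nonsplit extension of $\eta_I$ by $\eta_{I\smallsetminus j}$ occurs as a subquotient. So $\eta^{\boxtimes d}$ is uniserial, with constituents $V_0,\dots,V_d$.

\textbf{Step 2.} The representation $\Pi$ has no one-dimensional subquotient $\chi\circ\det$. Both $\Pi$ and $\Phi(V)$ surject onto $\Phib(V)$ with $N$-trivial kernel. Hence $\Pi=\n\Pi$ is a quotient of $\Pi\otimes\n\cong\Phi(V)\otimes\n=\Phi(V)$. By right exactness, $\chi$ would be a subquotient of $\Phi(V'')$ for an irreducible constituent $V''$ of $V$. Such a $V''$ is a constituent of $V[\m]$. Since $\Phib(V'')$ is irreducible and not $N$-trivial, $\chi$ would occur in $\Phi(V'')^N$.

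By Lemma \ref{lem:inv}, $\eta$ would then be reducible and $\chi\in\{\eta_1,\eta_2\}$. But $\chi^2=\zeta=\eta_1\eta_2\omega_N$ by Corollary \ref{cor:V}. So $\eta_1/\eta_2=\omega^{\pm1}$, which is excluded.

Consequently $\pi$ and $V(\pi)$ have isomorphic lattices of subrepresentations. The $r$ summands $\eta^{\boxtimes d}$ give $r$ summands of $\pi$. The diagonal in any two of them is a common complement, so these summands are isomorphic. With Step 1, this gives the structure asserted in (i)--(iii). Let $\pi_i$ correspond to $V_i$. The equivariant local system spanned by $J(\pi_i)^{\varphi=1}$ on $U$ is $V_i$, so the $\pi_i$ are distinct.

\textbf{Step 3.} An irreducible admissible $\pi'$ of infinite dimension and finite rank is determined by its central character and the $P$-representation $\n\pi'$. Indeed, apply Lemma \ref{lem:PG} to the graph of an isomorphism $\n\pi'\cong\n\pi''$. We obtain a subrepresentation of $\pi'\oplus\pi''$ that meets each summand in a finite-dimensional, hence zero, subrepresentation. It is the graph of an isomorphism. Since $\n\pi_i\cong\Phib(V_i)$, the set of the $\pi_i$ depends only on $\rhobar^{\rm ss}$.

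By \cite{BL} and the previous paragraph, $\pi'$ is non-supersingular exactly when $\n\pi'\cong C^\infty_c(N,k)\otimes\chi$ for a character $\chi$. By \eqref{eq:cores},
\[J(C_c^\infty(N,k)\otimes\chi)=\Ob\otimes\chi\omega_N^{-1}=\cF\big((\chi\omega_N^{-1})^{\boxtimes d}\big).\]
So the constituents attached to representations of $\bG_d$ of dimension $>1$ are supersingular. By Proposition \ref{prop:J}(i), $\pi_0$ and $\pi_d$ are not. Finally, suppose one of these two were the twist of the Steinberg representation by $\chi$. Then $\chi$ would be a constituent of $\rho_0$ with $\chi^2=\zeta=\omega_N^{-1}\det\rho_0$, which is excluded. So they are principal series.
\end{proof}

\begin{thebibliography}{DHKZ}
\bibitem[AL]{AL} J.~Ansch\"utz, A.-C.~Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}, arXiv:2111.11116.
\bibitem[BL]{BL} L.~Barthel, R.~Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994).
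\bibitem[Ber1]{Ber1} L.~Bertoletti, \emph{Finite length for unramified $\GL_2$: beyond multiplicity one}, arXiv:2505.20134.
\bibitem[Ber2]{Ber2} L.~Bertoletti, \emph{Finite length for unramified $\GL_2$: beyond multiplicity one, non-semisimple case}, arXiv:2607.23129.
\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[BHH$^+$a]{CR} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Conjectures and results on modular representations of $\GL_n(K)$ for a $p$-adic field $K$}, Mem. Amer. Math. Soc. 315 (2025).
\bibitem[BHH$^+$b]{MV} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Multivariable $(\varphi,\cO_K^\times)$-modules and local-global compatibility}, arXiv:2211.00438.
\bibitem[BHH$^+$c]{FL} C.~Breuil, F.~Herzig, Y.~Hu, S.~Morra, B.~Schraen, \emph{Finite length for unramified $\GL_2$}, arXiv:2501.03644.
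\bibitem[BP]{BP} C.~Breuil, V.~Pa\v sk\=unas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).
\bibitem[BDJ]{BDJ} K.~Buzzard, F.~Diamond, F.~Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).
\bibitem[Col]{Col} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[DLLM]{DLLM} A.~Dotto, D.~Le, B.~V.~Le Hung, S.~Morra, \emph{A note on finite length for $\GL_2$}, arXiv:2611.20896.
\bibitem[Dri]{Dri} V.~Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}, Amer. J. Math. 105 (1983).
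\bibitem[Fal]{Fal} G.~Faltings, \emph{Almost \'etale extensions}, Ast\'erisque 279 (2002).
\bibitem[Far]{Far} L.~Fargues, \emph{Simple connexit\'e des fibres d'une application d'Abel--Jacobi et corps de classes local}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GR]{GR} O.~Gabber, L.~Ramero, \emph{Foundations for almost ring theory}, arXiv:math/0409584.
\bibitem[HW]{HW} Y.~Hu, H.~Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, arXiv:2009.09640.
\bibitem[Kim]{Kim} D.~Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.
\bibitem[Lau]{Lau} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).
\bibitem[New]{New} J.~Newton, \emph{Completed cohomology of Shimura curves and a $p$-adic Jacquet--Langlands correspondence}, Math. Ann. 355 (2013).
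\bibitem[Pa\v s]{Pas} V.~Pa\v sk\=unas, \emph{On the restriction of representations of $\GL_2(F)$ to a Borel subgroup}, Compos. Math. 143 (2007).
\bibitem[Sch1]{pH} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
\bibitem[Sch2]{LT} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[Sch3]{ECD} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Sor]{Sor} R.~Sorgdrager, \emph{Gelfand--Kirillov dimensions and the $p$-adic Langlands program}, PhD thesis, 2026.
\bibitem[Sta]{St} \emph{The Stacks project}.
\bibitem[Zha]{Zhao} J.~Zhao, \emph{Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations}, with an appendix by Y.~Hu, arXiv:2611.04350.
\end{thebibliography}

\end{document}
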